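\documentclass[leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\H{{\cal H}}
\def\e{\epsilon}
\def\d{\delta}
\def\k{\kappa}
\def\p{\partial}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\VT}{Var\,Tan}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\begin{document}

\begin{center}\Large\textbf{Unique tangent behavior for varifolds holds exactly in dimension 1}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 1cm

\centerline{\large\textbf{Abstract.}}

We prove that a 1-varifold with locally bounded first variation, in a Riemannian or reversible Finsler manifold, has exactly one tangent varifold at every point. For all $2\le k<n$, uniqueness fails even for stationary rectifiable $k$-varifolds in $\R^n$ whose multiplicity lies between $1$ and $1+\e$.

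\setcounter{section}{-1}

\section{Introduction}

A tangent varifold of $V$ at a point is a limit of dilations of $V$ along some sequence of scales. When $V$ is stationary, the monotonicity formula provides such limits, but it does not compare the limits along different sequences. The question whether they agree goes back to Allard (\cite{All72} 6.5) and Simon (\cite{Sim83} \S42).

For stationary varifolds of dimension 1 they do. Allard and Almgren \cite{AA76} proved this when the density is bounded away from zero. Hirsch removed this hypothesis in the plane (see the account in \cite{Lia18}). Liang \cite{Lia18} removed it in every Riemannian manifold, by reducing to the planar case through weighted projections.

In higher dimensions uniqueness is known under additional assumptions: for instance for soap films in $\R^3$ \cite{Tay76}, for area minimizing 2-currents \cite{Whi83}, and when one tangent cone has multiplicity one and an isolated singularity \cite{Sim83a}. There are also counterexamples. That of Hutchinson and Meier \cite{HM86} is not stationary, and that of Kiselman \cite{Kis91} is not rectifiable. Kol\'a\v r \cite{Kol15} constructed stationary rectifiable 2-varifolds in $\R^4$ with several tangents, but their density is not bounded away from zero. To our knowledge, no stationary example was known in codimension 1. Nor was one known with a lower density bound, which is the setting of \cite{AA76} and of Allard's regularity theorem.

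We first show that in dimension 1, neither stationarity nor the Riemannian structure is needed.

\begin{thm}\label{A}
Let $M$ be a manifold with a $C^1$ Riemannian metric, or more generally a reversible Finsler metric (Definition \ref{finsler}). Let $V$ be a 1-varifold on $M$ with locally bounded first variation. Then at every point of $M$, $V$ has a finite density and exactly one tangent varifold, which is a cone.
\end{thm}

This contains the main theorem of \cite{Lia18}, and the proof does not use that theorem or its planar case. We then show that the dimension cannot be raised, even with a lower density bound. In $\R^3=\C\times\R$, let $\Pi=\C\times\{0\}$, and for $a\in\R$ let $P_a$ be the vertical plane $\R e^{ia}\times\R$.

\begin{thm}\label{B}
For every $\e>0$ there is a stationary rectifiable 2-varifold $V$ in $\R^3$ with the following properties.

$1^\circ$ Almost everywhere, the multiplicity of $V$ equals $1$ outside $\Pi$, and lies in $[1,1+\e]$ on $\Pi$.

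$2^\circ$ The set of tangent varifolds of $V$ at the origin is
\[\VT(V,0)=\{V_\Pi+V_{P_a}+V_{P_{-a}}:a\in\R\}.\]

$3^\circ$ For small $r$, \ $0\le |V|(B(0,r))/(\pi r^2)-3\le C/|\log r|$.
\end{thm}

Thus all the tangent cones are integral, and they include a continuum of non-congruent unions of three planes of multiplicity one. The exponent of $|\log r|$ in $3^\circ$ is the best possible, since any larger one forces uniqueness (Proposition \ref{dini}). Together, the two theorems cover all dimensions and codimensions.

\begin{cor}\label{Cor}
Let $1\le k<n$ and $\e>0$. The following are equivalent.

$1^\circ$ $k=1$.

$2^\circ$ Every $k$-varifold in $\R^n$ with locally bounded first variation has exactly one tangent varifold at every point.

$3^\circ$ Every stationary rectifiable $k$-varifold in $\R^n$ with multiplicity in $[1,1+\e]$ has exactly one tangent varifold at every point.
\end{cor}

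We do not settle the case of stationary \emph{integral} varifolds of dimension at least 2. Our construction uses infinitely many real values of the multiplicity on $\Pi$.

Let us describe the proofs. For Theorem \ref{A} (Section 2), a variant of Allard's monotonicity argument shows that the squared angle between $V$ and the radial direction is integrable against $|x|^{-1}$. We then exhibit a large family of 0-homogeneous vector fields whose tangential divergence is quadratic in this angle. Each of them gives a quantity that converges as the scale tends to zero, and these limits determine the tangent.

For Theorem \ref{B}, the mechanism is as follows. Take a minimal half plane standing on $\Pi$, which meets $\Pi$ orthogonally along one half of its boundary, and at an angle close to $\frac\pi2-\beta$ along the other half. It turns slowly around the vertical axis as the scale decreases. The force that it exerts on $\Pi$ is balanced by its mirror images and by jumps in the multiplicity of $\Pi$. A half turn uses up about $2\beta$ of this multiplicity, however small $\beta$ is. So infinitely many half turns are possible, provided that $\beta$ can be decreased along the way. It can be changed only where the contact curve meets its own mirror image, and this leads to a fixed point problem. We describe the half planes in Section 3, solve the fixed point problem in Section 4, and assemble the varifold in Section 5. Section 6 treats the decay of the density.

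The half planes come from the classical Weierstrass representation. Balancing a contact angle by a weight on the wall is Young's law, which was formulated for varifolds by Kagaya and Tonegawa \cite{KT17}. Slowly rotating blow-ups were constructed for two-phase free boundary problems in \cite{AK20,BET22}.

\section{Definitions and preliminaries}

\subsection{Basic notations}

$B(x,r)$ is the open Euclidean ball, $\H^k$ the Hausdorff measure, $c_k$ the volume of the unit ball of $\R^k$, and $G(n,k)$ the Grassmannian. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Varifolds and tangents}

We follow \cite{All72,Sim83}. A $k$-varifold in an open set $U\subset\R^n$ is a Radon measure $V$ on $U\times G(n,k)$. Its projection to $U$ is denoted by $|V|$. Its density at $x$ is $\Theta(V,x)=\lim_{r\to0}|V|(B(x,r))/(c_kr^k)$, when the limit exists. For a $k$-rectifiable set $E$ and a positive, locally integrable multiplicity $\theta$ on $E$, the rectifiable varifold $V_{E,\theta}$ is given by
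\[\int f\,dV_{E,\theta}=\int_E f(x,T_xE)\,\theta(x)\,d\H^k(x).\]
We write $V_E=V_{E,1}$.

\begin{defn}
The dilations $V_{x,r}$ of $V$ are defined by
\[\int f\,dV_{x,r}=r^{-k}\int f\Big(\frac{y-x}r,S\Big)\,dV(y,S).\]
$\VT(V,x)$ is the set of weak limits of $V_{x,r_i}$ along sequences $r_i\to0$; the zero varifold is allowed. A varifold $W$ in $\R^n$ is a cone if $W_{0,r}=W$ for all $r>0$.
\end{defn}

\subsection{The first variation}

The first variation of $V$ is $\d V(Y)=\int\dv_SY(x)\,dV(x,S)$, for $Y\in C^1_c(U,\R^n)$. We call $V$ stationary if $\d V=0$. For a stationary $V$ in $\R^n$ the density exists, and the monotonicity formula (\cite{Sim83} \S40) reads
\be\label{mono}
\frac{|V|(B(0,r))}{c_kr^k}-\Theta(V,0)=\frac1{c_k}\int_{0<|x|<r}\frac{|x^\perp|^2}{|x|^{k+2}}\,dV(x,S),
\ee
where $x^\perp$ is the projection of $x$ to $S^\perp$.

Theorem \ref{A} is local, so we work in a chart.

\begin{defn}\label{finsler}
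A reversible Finsler metric on $U$ is a function $F:U\times\R^n\to[0,\infty)$ such that:

$1^\circ$ $F(x,\lambda v)=|\lambda|F(x,v)$ for $\lambda\in\R$, and $F(x,v)>0$ for $v\ne0$;

$2^\circ$ $F$ and $\p_vF$ are $C^1$ on $U\times(\R^n\setminus\{0\})$;

$3^\circ$ $\p_v^2(F^2)$ is positive definite for $v\neq 0$.

The first variation of a 1-varifold $V$ with respect to $F$ (cf. \cite{DDG18}) is
\[\d_FV(Y)=\int\big[\p_xF(x,\tau)\cdot Y(x)+\p_vF(x,\tau)\cdot DY(x)\tau\big]\,dV(x,S),\]
where $\tau$ is a Euclidean unit vector spanning $S$. It is locally bounded if there is a Radon measure $|\d_FV|$ on $U$ with $|\d_FV(Y)|\le\int|Y|\,d|\d_FV|$ for all $Y\in C^1_c(U,\R^n)$.
\end{defn}

\begin{rem}
A $C^1$ Riemannian metric $g$ corresponds to $F(x,v)=g_x(v,v)^{1/2}$. The intrinsic varifold is then $F(x,\tau)V$, and $\d_FV$ is its usual first variation. Once $|V|(B(x,r))\le Cr$ is known, a change of chart acts on the tangents at $x$ through its differential at $x$, and a positive continuous weight acts through its restriction to $\{x\}\times G(n,1)$. Hence uniqueness does not depend on these choices.
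\end{rem}

\subsection{Two classical theorems}

We use Green's formula for $C^1$ one-forms on a plane domain bounded by a rectifiable Jordan curve. We also use the following form of Kakutani's theorem.

\begin{thm}[\cite{Fan52,Gli52}]\label{KFG}
Let $K$ be a nonempty compact convex subset of a locally convex Hausdorff space. Let $\Phi$ assign to each $b\in K$ a nonempty convex set $\Phi(b)\subset K$, and suppose that its graph is closed. Then $b\in\Phi(b)$ for some $b\in K$.
\end{thm}

\section{Uniqueness of tangents for 1-varifolds with bounded first variation}

In this section $V$ is as in Theorem \ref{A}, and the point under study is the origin of a chart $U$. Fix a ball $B=B(0,R)$ with closure in $U$.

Let $N=F(0,\cdot)$, which is a norm, and let $\ell=\nabla N$. The map $\ell$ is odd, positively 0-homogeneous, and $C^1$ away from $0$. We have $\ell(v)\cdot v=N(v)$ and $|\ell(v)\cdot w|\le N(w)$. Since $N^2/2$ is uniformly convex,
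\be\label{conv}
1-\ell(e)\cdot v\ge c|v-e|^2\quad\text{whenever }N(e)=N(v)=1.
\ee
Given $(x,S)$, put
\[\rho=N(x),\qquad e=x/\rho\ \ (x\ne0),\qquad v=\tau/N(\tau),\qquad d\mu=N(\tau)\,dV.\]
No integrand below depends on the sign of $v$. For $x\ne0$ we choose the sign so that $\ell(e)\cdot v\ge0$. As $\ell(v)\cdot e\le1$, (\ref{conv}) gives
\be\label{q}
q(x,S):=1-(\ell(e)\cdot v)(\ell(v)\cdot e)\ge c|v-e|^2.
\ee

On $B$ we have $|\p_xF(x,\tau)|\le C$ and $|\p_vF(x,\tau)-\ell(\tau)|\le C|x|$. Hence, with the finite measure $\nu=|\d_FV|+C|V|$ on $B$,
\be\label{hyp}
\Big|\int\ell(v)\cdot DY\,v\,d\mu\Big|\le\int\big(|Y|+|x||DY|\big)\,d\nu\qquad\text{for all }Y\in C^1_c(B,\R^n).
\ee
This is the only property of $V$ that we use.

\begin{lem}\label{dens}
We have $|V|(B(0,r))\le Cr$ for small $r$, and
\[\int_{0<|x|<R/2}\frac q\rho\,d\mu<\infty.\]
\end{lem}

\begin{proof}
The field $Z_r(x)=x/(\rho+r)$ is $C^1$ on $\R^n$, and $|Z_r|+|x||DZ_r|\le C$ uniformly in $r>0$. Moreover
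\[\ell(v)\cdot DZ_r\,v=\frac1{\rho+r}-\frac{\rho(1-q)}{(\rho+r)^2}=\frac{r+\rho q}{(\rho+r)^2}\ge0,\]
where $\rho q$ is read as $0$ at $x=0$. Take $\chi\in C^1_c(B)$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,R/2)$, and apply (\ref{hyp}) to $\chi Z_r$. The term containing $\nabla\chi$ is at most $C|V|(B)$. Therefore
\[\int_{|x|<R/2}\frac{r+\rho q}{(\rho+r)^2}\,d\mu\le C\]
for all $r>0$. The integrand is at least $1/(4r)$ where $\rho\le r$, which gives the first claim. The second follows from Fatou's lemma as $r\to0$.
\end{proof}

\begin{lem}\label{limit}
Let $H$ be smooth and positively 1-homogeneous on $\R^n\setminus\{0\}$, and let $X(x)=\nabla H(\ell(x))$. Then for every $\psi\in C_c((0,\infty))$, the quantity
\[A(r)=\frac1r\int\psi(\rho/r)\,(\ell(e)\cdot v)\,(\ell(v)\cdot X(x))\,d\mu\]
has a limit as $r\to0$.
\end{lem}

\begin{proof}
The field $X$ is $C^1$ away from $0$ and 0-homogeneous, so $DX(x)e=0$ and $|DX|\le C/\rho$. Also $DX(x)=D^2H(\ell(x))D\ell(x)$, and $D^2H(\xi)\xi=0$ by homogeneity. Since $D^2H$ is symmetric, $\ell(e)\cdot DX(x)w=0$ for every $w$. These two cancellations and (\ref{q}) give
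\be\label{quad}
|\ell(v)\cdot DX\,v|=|(\ell(v)-\ell(e))\cdot DX\,(v-e)|\le C\frac q\rho.
\ee

Suppose that $\psi$ is supported in $(0,T)$, and let $\Psi(t)=\int_t^\infty\psi$. For small $r_1<r_2$, put $h=\Psi(\rho/r_2)-\Psi(\rho/r_1)$ and $Y=hX$. This field is $C^1$, has compact support in $\{0<\rho<Tr_2\}$, and satisfies $|Y|+|x||DY|\le C$. We compute
\[\int\ell(v)\cdot DY\,v\,d\mu=A(r_1)-A(r_2)+\int h\;\ell(v)\cdot DX\,v\,d\mu.\]
By (\ref{hyp}) and (\ref{quad}),
\[|A(r_1)-A(r_2)|\le C\int_{0<\rho<Tr_2}\frac q\rho\,d\mu+C\nu(\{0<\rho<Tr_2\}).\]
The right side tends to $0$ with $r_2$, by Lemma \ref{dens} and the finiteness of $\nu$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{A}]
By Lemma \ref{dens}, every sequence $V_{0,r_i}$ with $r_i\to0$ has a convergent subsequence, and every $W\in\VT(V,0)$ satisfies $|W|(\{0\})=0$. For $f\in C_c(\R^n\setminus\{0\})$,
\[\frac1r\int|f(x/r)|\,q\,d\mu\le C\int_{0<\rho<Cr}\frac q\rho\,d\mu\longrightarrow0.\]
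Thus $q=0$ $W$-almost everywhere, which means $S=\R x$ by (\ref{q}). In particular $W$ is determined by $|W|$.

Where $v=e$, Euler's identity gives $(\ell(e)\cdot v)(\ell(v)\cdot X)=H(\ell(e))$. Hence
\be\label{moments}
\int\psi(\rho)\,H(\ell(e))\,N(x/|x|)\,d|W|(x)=\lim_{r\to0}A(r),
\ee
and the right side does not depend on $W$.

The continuous map $e\mapsto\ell(e)/|\ell(e)|$ is injective on $\{N=1\}$. Indeed, suppose that $\ell(e)=\lambda\ell(e')$ with $\lambda>0$. Pairing with $e$ and with $e'$ gives $\lambda=1$, and then $e=e'$ by (\ref{conv}). Since $H$ is an arbitrary smooth function on the Euclidean unit sphere, the functions $H\circ\ell$ are dense in $C(\{N=1\})$. So the integrals (\ref{moments}) determine $|W|$ on $\R^n\setminus\{0\}\simeq(0,\infty)\times\{N=1\}$, and $W$ is unique.

Dilations of a tangent are tangents, so $W$ is a cone. Then $|W|$ gives no mass to $\p B(0,1)$, and $|V|(B(0,r))/r\to|W|(B(0,1))$.
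\end{proof}

\begin{rem}
Consider the plane curve $t\mapsto t\exp(i\log\log(1/|t|))$, for small $|t|$. Its total curvature in $B(0,r)\setminus B(0,r/2)$ is $O(1/|\log r|)$, and every line through the origin is one of its tangents. So it is not enough that the first variation on dyadic annuli tends to zero.
\end{rem}

\section{Minimal half planes with prescribed contact angle}

From now on, points of $\R^3=\C\times\R$ are written $(x+iy,z)$, and $\Pi$ is identified with $\C$. Let $\HH=\{w=s+it:t>0\}$. Fix $0<\k\le1/10$, and set
\[K=\{b\in L^\infty(\R):0\le b\le\k,\ \ b=0\text{ on }(-\infty,0)\}.\]
With the weak* topology, $K$ is compact, convex and metrizable. To $b\in K$ we associate the holomorphic function
\[G_b(w)=u+i\phi=\frac1{\pi i}\int_0^\infty\Big(\frac1{\sigma-w}-\frac\sigma{1+\sigma^2}\Big)b(\sigma)\,d\sigma,\qquad w\in\HH.\]
Its real part $u$ is the Poisson integral of $b$. Hence $0\le u\le\k$, and $u(s+it)\to b(s)$ as $t\to0$ for almost every $s$. Also
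\be\label{Gprime}
|G_b'(w)|\le\frac1\pi\int_0^\infty\frac{b(\sigma)}{|\sigma-w|^2}\,d\sigma=\frac{u(w)}t.
\ee
For $r>0$ put $\omega_b(r)=\phi(ir)$. A direct computation gives
\be\label{omega}
\omega_b(1)=0,\qquad r\omega_b'(r)=\frac1\pi\int_0^\infty\frac{2\sigma}{(1+\sigma^2)^2}\,b(r\sigma)\,d\sigma\ge0.
\ee

The form $\frac12\big(e^{G_b}dw+\overline{e^{-G_b}dw}\big)$ is closed. A primitive $\zeta=\zeta_b:\HH\to\C$ is harmonic, and
\be\label{dzeta}
\p_s\zeta=e^{i\phi}\cosh u,\qquad\p_t\zeta=ie^{i\phi}\sinh u.
\ee
So $\zeta$ is Lipschitz and extends to $\overline\HH$. We normalize it by $\zeta(0)=0$, and define
\[X_b(w)=(\zeta_b(w),t),\qquad\Sigma_b=X_b(\HH).\]
By (\ref{dzeta}), $\p_sX_b$ and $\p_tX_b$ are orthogonal and both have length $\cosh u$. Thus $X_b$ is a conformal harmonic immersion, and it maps $\R$ into $\Pi$. We omit the index $b$ when no confusion is possible.

\begin{lem}\label{bilip}
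Let $w_j=s_j+it_j$, $j=1,2$, be distinct points of $\overline\HH$. Put $r=|w_2-w_1|$ and $T=\max(t_1,t_2,r)$, and let $\bar u\le\k$ be the supremum of $u$ on $[s_1,s_2]\times(0,T]$. Then
\be\label{flat}
|\zeta(w_2)-\zeta(w_1)-e^{i\phi(s_1+iT)}(s_2-s_1)|\le4\bar u\,r.
\ee
In particular $r/2\le|X(w_2)-X(w_1)|\le2r$. Hence $\Sigma_b$ is a connected, embedded, real analytic minimal surface, closed in $\{z>0\}$.
\end{lem}

\begin{proof}
Integrate $d\zeta$ along the polygon with vertices $w_1$, $s_1+iT$, $s_2+iT$, $w_2$. The vertical sides have total length at most $2r$, so they contribute at most $2r\sinh\bar u$. On the horizontal side, (\ref{Gprime}) gives $|\phi-\phi(s_1+iT)|\le\bar ur/T\le\bar u$, and therefore
\[|\p_s\zeta-e^{i\phi(s_1+iT)}|\le\bar u+\cosh\bar u-1.\]
As $\bar u\le1/10$, we get (\ref{flat}). The vector $(e^{i\phi(s_1+iT)}(s_2-s_1),\,t_2-t_1)$ has length $r$, and the two-sided bound follows.
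\end{proof}

Taking $w_1=0$ and $w_2=s>0$ gives $|e^{-i\omega(s)}\zeta(s)-s|\le\frac25s$. So, with the principal branch of the argument,
\[\alpha_b(s)=\omega_b(s)+\operatorname{Arg}\big(e^{-i\omega_b(s)}\zeta_b(s)\big),\qquad s>0,\]
is a continuous determination of the argument of $\zeta_b(s)$, and
\be\label{alpha}
|\alpha_b(s)-\omega_b(s)|\le1.
\ee

\begin{lem}\label{cont}
$1^\circ$ If $b_n\to b$ in $K$, then $\alpha_{b_n}(s)\to\alpha_b(s)$ for every $s>0$, and $V_{\Sigma_{b_n}}\to V_{\Sigma_b}$.

$2^\circ$ Let $b^r(\sigma)=b(r\sigma)$. Then $r^{-1}\Sigma_b$ is the image of $\Sigma_{b^r}$ under the rotation of angle $\omega_b(r)$ about the vertical axis.
\end{lem}

\begin{proof}
$1^\circ$ For fixed $w$, the kernel defining $G_b(w)$ is integrable, so $G_{b_n}\to G_b$ pointwise on $\HH$. By (\ref{dzeta}), $DX_{b_n}\to DX_b$ pointwise and boundedly. Integrating along rays from $0$ gives $X_{b_n}\to X_b$ on $\HH$. The uniform Lipschitz bound extends this to $\overline\HH$, and so $\alpha_{b_n}(s)\to\alpha_b(s)$. Finally
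\[\int f\,dV_{\Sigma_b}=\int_\HH f\big(X_b(w),DX_b(w)(\R^2)\big)\cosh^2u\,ds\,dt.\]
Since $|X_b(w)|\ge|w|/2$, dominated convergence applies when $f$ is continuous with compact support.

$2^\circ$ The holomorphic functions $G_{b^r}(w)$ and $G_b(rw)-i\omega_b(r)$ have the same real part, and both are real at $w=i$. So they are equal, and (\ref{dzeta}) gives $\zeta_b(rw)/r=e^{i\omega_b(r)}\zeta_{b^r}(w)$.
\end{proof}

For a vector field $Y=(Y_1,Y_2,Y_3)$ on $\R^3$, consider the one-form on $\Pi$
\[\lambda_Y=Y_1\,dy-Y_2\,dx,\qquad d\lambda_Y=\dv_\Pi Y\;dx\wedge dy.\]
We write $\zeta^*\lambda_Y$ for its pullback by the Lipschitz curve $\zeta|_\R$.

\begin{lem}\label{firstvar}
If $Y\in C^1_c(\R^3,\R^3)$ and $Y_3=0$ on $\Pi$, then
\[\d V_{\Sigma_b}(Y)=\int_0^\infty\tanh b(s)\;\zeta^*\lambda_Y.\]
\end{lem}

\begin{proof}
The function $Y\circ X$ has bounded support. Since $X$ is conformal, injective and harmonic,
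\[\d V_{\Sigma_b}(Y)=\int_\HH\nabla X\cdot\nabla(Y\circ X)=-\lim_{t\to0}\int_\R\p_tX\cdot Y(X)\,ds,\]
where the last integrand is evaluated at $s+it$. By (\ref{dzeta}), $\p_tX=(i\tanh u\;\p_s\zeta,1)$. Writing $\zeta=x+iy$, we obtain
\[-\p_tX\cdot Y(X)=\tanh u\,\big(Y_1(X)\,\p_sy-Y_2(X)\,\p_sx\big)-Y_3(X).\]
As $t\to0$, the last term tends to $0$ in $L^1(\R)$. For $j=1,2$, $\tanh u\;Y_j(X)$ tends to $\tanh b\;Y_j(\zeta(s),0)$ in $L^1(\R)$, by dominated convergence. The derivatives $\p_s\zeta(\cdot+it)$ are bounded and converge weakly* to the derivative of $\zeta|_\R$. The formula follows, because $b=0$ on $(-\infty,0)$.
\end{proof}

\section{A half plane that turns infinitely many times}

We now choose $b$ so that the contact angle is constant as long as the curve $\zeta(s)$, $s>0$, stays off the real axis. Put
\[\beta_j=\k\,2^{-|j|}\quad(j\in\Z),\qquad\text{so that}\quad\sum_j\beta_j=3\k.\]
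Define $\beta^\pm:\R\to(0,\k]$ by $\beta^\pm=\beta_j$ on $(j\pi,(j+1)\pi)$, and
\[\beta^-(j\pi)=\min(\beta_{j-1},\beta_j),\qquad\beta^+(j\pi)=\max(\beta_{j-1},\beta_j).\]
Then $\beta^-$ is lower semicontinuous and $\beta^+$ is upper semicontinuous.

\begin{pro}\label{fixed}
There is $b\in K$ such that
\be\label{law}
\beta^-(\alpha_b(s))\le b(s)\le\beta^+(\alpha_b(s))\quad\text{for almost every }s>0.
\ee
For any such $b$, we have $\omega_b(r)\to-\infty$ as $r\to0$ and $\omega_b(r)\to+\infty$ as $r\to\infty$. Moreover $b^r\to0$ in $K$ as $r\to0$.
\end{pro}

\begin{proof}
For $b\in K$ let
\[\Phi(b)=\{\tilde b\in K:\beta^-\circ\alpha_b\le\tilde b\le\beta^+\circ\alpha_b\text{ a.e. on }(0,\infty)\}.\]
This set is convex and nonempty. Suppose that $b_n\to b$, $\tilde b_n\to\tilde b$ and $\tilde b_n\in\Phi(b_n)$. Let $A\subset(0,\infty)$ be bounded and measurable. By Lemma \ref{cont}, upper semicontinuity and Fatou's lemma,
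\[\int_A\tilde b=\lim_n\int_A\tilde b_n\le\limsup_n\int_A\beta^+\circ\alpha_{b_n}\le\int_A\beta^+\circ\alpha_b.\]
The lower bound is proved in the same way. So the graph of $\Phi$ is closed, and Theorem \ref{KFG} gives (\ref{law}).

The function $\omega$ is nondecreasing. If it were bounded on $(0,1]$, then $\alpha$ would be too, by (\ref{alpha}). Then (\ref{law}) would give $b\ge c>0$ a.e. on $(0,1)$. By (\ref{omega}), $r\omega'(r)\ge c/(2\pi)$ for $r\le1$, which contradicts boundedness. The same argument applies on $[1,\infty)$.

Finally $b^r(\sigma)\le\beta^+(\alpha(r\sigma))$ for almost every $\sigma>0$. The right side tends to $0$ as $r\to0$, since $\alpha(r\sigma)\to-\infty$.
\end{proof}

Fix this $b$ for the rest of the paper, and write $\Sigma=\Sigma_b$. For $j\in\Z$ let
\[J_j=\{s>0:j\pi<\alpha(s)<(j+1)\pi\},\qquad Z_j=\{\xi\in\C:j\pi<\operatorname{Im}\xi<(j+1)\pi\}.\]
The set $Q_j=\exp(Z_j)$ is the open upper or lower half of $\Pi$. The set $J_j$ may have infinitely many components. The next lemma shows that the corresponding arcs nevertheless bound a single set in $Q_j$, with multiplicity one.

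\begin{lem}\label{domains}
For each $j\in\Z$ there are a bounded open set $D_j\subset Q_j$ and a number $r_j>0$ such that:

$1^\circ$ $D_j\supset Q_j\cap B(0,r_j)$ and $\omega(2r_j)\ge(j-2)\pi$;

$2^\circ$ if $Y\in C^1_c(\R^3,\R^3)$ and $Y_2=0$ on the real axis of $\Pi$, then
\[\int_{J_j}\zeta^*\lambda_Y=\int_{D_j}\dv_\Pi Y\,d\H^2.\]
\end{lem}

\begin{proof}
Let $\Lambda(s)=\log|\zeta(s)|+i\alpha(s)$ for $s>0$. Then $e^\Lambda=\zeta$, so $\Lambda$ is injective and locally Lipschitz by Lemma \ref{bilip}. By Proposition \ref{fixed} and (\ref{alpha}), $\alpha$ runs from $-\infty$ to $+\infty$. Let $s_2$ be the first point where $\alpha=(j+2)\pi$, and let $s_1$ be the last point before $s_2$ where $\alpha=(j-1)\pi$. Since $\omega$ is nondecreasing, (\ref{alpha}) gives $\alpha(s')\ge\alpha(s)-2$ for $s'>s$. As $2<\pi$, it follows that $J_j\subset(s_1,s_2)$.

The simple arc $\Gamma=\Lambda([s_1,s_2])$ joins the two sides of the open strip
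\[Z=\{(j-1)\pi<\operatorname{Im}\xi<(j+2)\pi\},\]
and lies in $Z$ except for its endpoints. Put $r_j=s_1/2$. Then $\operatorname{Re}\xi\ge\log r_j$ on $\Gamma$, by Lemma \ref{bilip}. Let $\Omega$ be the component of $Z\setminus\Gamma$ that contains $Z\cap\{\operatorname{Re}\xi<\log r_j\}$. For $L<\log r_j$, the set $\Omega\cap\{\operatorname{Re}\xi>L\}$ is a Jordan domain bounded by $\Gamma$ and three segments, and $\Gamma$ is positively oriented in its boundary. Set
\[D_j=\exp(\Omega\cap Z_j).\]
This is a bounded open subset of $Q_j$. It satisfies $1^\circ$, since $\omega(s_1)\ge(j-1)\pi-1$.

Let $\lambda$ be a $C^1$ one-form with compact support in $Q_j$. Pull it back to $Z_j$ by the exponential, and extend it by zero. Green's formula on the above Jordan domain, with $L$ sufficiently negative, gives
\be\label{green}
\int_{J_j}\zeta^*\lambda=\int_{D_j}d\lambda.
\ee

Now let $Y$ be as in $2^\circ$. Take a smooth function $\chi$ with $\chi=0$ on $[-1,1]$ and $\chi=1$ outside $[-2,2]$. Apply (\ref{green}) to the restriction of $\chi(y/h)\lambda_Y$ to $Q_j$, and let $h\to0$. The left side tends to $\int_{J_j}\zeta^*\lambda_Y$ by dominated convergence. On the right side the integrand is
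\[\chi(y/h)\dv_\Pi Y+h^{-1}\chi'(y/h)Y_2.\]
Since $|Y_2|\le C|y|$ on $\Pi$, the second term is bounded uniformly in $h$, and it vanishes for $|y|>2h$. So the right side tends to $\int_{D_j}\dv_\Pi Y\,d\H^2$.
\end{proof}

\section{Non-uniqueness of tangents for stationary varifolds of dimension at least 2}

Given $\e>0$, take $\k=\min(1/10,\e/6)$. Let $\cal G$ be the group of order 4 generated by the reflections $y\mapsto-y$ and $z\mapsto-z$ of $\R^3$. Let $E_j\subset\Pi$ be the union of $D_j$ and its complex conjugate; these two sets are disjoint. Define
\be\label{defV}
\theta=1+2\sum_{j\in\Z}\tanh\beta_j\,(1-1_{E_j}),\qquad V=V_{\Pi,\theta}+\sum_{g\in\cal G}V_{g\Sigma}.
\ee
Then $1\le\theta\le1+6\k\le1+\e$, and $V$ is a $\cal G$-invariant rectifiable 2-varifold in $\R^3$.

\begin{pro}\label{stat}
$V$ is stationary in $\R^3$.
\end{pro}

\begin{proof}
Since $V$ is $\cal G$-invariant, averaging over $\cal G$ shows that it suffices to test with fields $Y\in C^1_c(\R^3,\R^3)$ satisfying $Y\circ g=g\circ Y$ for all $g\in\cal G$. For such a field, $Y_3=0$ on $\Pi$, $Y_2=0$ on $\{y=0\}$, and $\dv_\Pi Y$ is even in $y$. Also $\d V_{g\Sigma}(Y)=\d V_\Sigma(Y)$ for all $g\in\cal G$.

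Consider the set of $s>0$ where $\alpha(s)\in\pi\Z$. On it the Lipschitz function $\operatorname{Im}\zeta$ vanishes, so its derivative vanishes almost everywhere there. Also $Y_2(\zeta(s),0)=0$ on this set. Hence $\zeta^*\lambda_Y=0$ almost everywhere on it, and the values of $b$ there play no role. On $J_j$ we have $b=\beta_j$ almost everywhere, by (\ref{law}). Lemmas \ref{firstvar} and \ref{domains} now give
\[\sum_{g\in\cal G}\d V_{g\Sigma}(Y)=4\sum_j\tanh\beta_j\int_{J_j}\zeta^*\lambda_Y=2\sum_j\tanh\beta_j\int_{E_j}\dv_\Pi Y\,d\H^2.\]
On the other hand $\int_\Pi\dv_\Pi Y\,d\H^2=0$, so
\[\d V_{\Pi,\theta}(Y)=\int_\Pi\theta\,\dv_\Pi Y\,d\H^2=-2\sum_j\tanh\beta_j\int_{E_j}\dv_\Pi Y\,d\H^2.\]
The two contributions cancel.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{B}, $1^\circ$ and $2^\circ$]
Let $p\in\Pi$ lie off the real axis. If $p\notin E_j$, then $|p|\ge r_j$, and so $(j-2)\pi\le\omega(2|p|)$ by Lemma \ref{domains}. Summing $\beta_j\le\k2^j$ over these $j$ gives
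\be\label{theta}
0\le\theta(p)-1\le16\k\,2^{\omega(2|p|)/\pi}.
\ee
The right side tends to $0$ as $p\to0$. Hence $(V_{\Pi,\theta})_{0,r}\to V_\Pi$ as $r\to0$.

For the zero element of $K$, the surface $\Sigma_0$ is the half plane $P_0\cap\{z>0\}$. Suppose that $r_n\to0$ and $e^{i\omega(r_n)}\to e^{ia}$. We have $b^{r_n}\to0$ by Proposition \ref{fixed}, so Lemma \ref{cont} gives
\be\label{blow}
(V_\Sigma)_{0,r_n}\to V_{P_a\cap\{z>0\}}.
\ee
Summing over $\cal G$, we get $V_{0,r_n}\to V_\Pi+V_{P_a}+V_{P_{-a}}$. Every sequence of scales tending to $0$ has a subsequence of this kind. Every $a$ occurs, because $\omega$ is continuous and tends to $-\infty$ at $0$. This proves $2^\circ$.

For $1^\circ$ it remains to show that the surfaces $g\Sigma$ overlap only in an $\H^2$-null set. Two of them lie in $\{z>0\}$, namely $\Sigma$ and its image $\Sigma'$ under $y\mapsto-y$. The other two are their reflections in $\Pi$. Both $\Sigma$ and $\Sigma'$ are connected real analytic surfaces, closed in $\{z>0\}$. If they met in a set of positive area, they would coincide by analytic continuation. This is excluded by (\ref{blow}) with $a=\pi/4$, since $P_{\pi/4}\ne P_{-\pi/4}$.
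\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{Cor}]
Theorem \ref{A} shows that $1^\circ$ implies $2^\circ$, and $2^\circ$ clearly implies $3^\circ$. Suppose that $2\le k<n$. Take the product of the varifold (\ref{defV}) with $\R^{k-2}$, inside $\R^{k+1}\subset\R^n$. It is rectifiable with multiplicity in $[1,1+\e]$, and it is stationary by Fubini's theorem. Its tangents at $0$ include the products of all the cones $V_\Pi+V_{P_a}+V_{P_{-a}}$ with $\R^{k-2}$. So $3^\circ$ fails.
\end{proof}

\section{The decay of the density}

\begin{proof}[\bf Proof of Theorem \ref{B}, $3^\circ$]
By $2^\circ$ we have $\Theta(V,0)=3$, so the lower bound follows from (\ref{mono}). In the upper bound, constants may depend on $\k$.

Put $m(r)=2^{\omega(r)/\pi}$, a nondecreasing function. Since $\omega\le0$ on $(0,1]$, (\ref{law}) and (\ref{alpha}) give $cm\le b\le Cm$ a.e. on $(0,1)$. Keeping only $1\le\sigma\le2$ in (\ref{omega}), we get $r\omega'(r)\ge cm(r)$ for $r\le1/2$. This says that $-r(1/m)'(r)\ge c$, and therefore
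\be\label{m}
m(r)\le C/|\log r|\qquad\text{for }r\le1/4.
\ee
By (\ref{theta}) and (\ref{m}), for small $r$,
\[|V_{\Pi,\theta}|(B(0,r))\le\pi r^2(1+C/|\log r|).\]

Next, split the Poisson integral of $b$ at $\sigma=\sqrt r$. For $|w|\le3r$ this gives
\[u(w)\le Cm(\sqrt r)+C\sqrt r\le C/|\log r|.\]
Then (\ref{flat}) with $w_1=0$ shows that $|X(w)|\ge(1-C/|\log r|)|w|$ for $|w|\le2r$. The set $X^{-1}(B(0,r))$ lies in $\{|w|\le2r\}$, so it lies in the half disc of radius $r(1+C/|\log r|)$. The area element is $\cosh^2u\,ds\,dt$, and hence
\[\H^2(\Sigma\cap B(0,r))\le\tfrac\pi2r^2(1+C/|\log r|).\]
Adding the four sheets and the plane gives $3^\circ$.
\end{proof}

The following criterion is standard. We include its proof to show that the exponent above cannot be increased.

\begin{pro}\label{dini}
Let $V$ be a stationary rectifiable $k$-varifold in $\R^n$ with multiplicity at least $1$. Suppose that for some $a>1$ and all small $r$, the left side of (\ref{mono}) is at most $C|\log r|^{-a}$. Then $\VT(V,0)$ has exactly one element.
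\end{pro}

\begin{proof}
Let $f$ be $C^1$ with compact support in $\{1/T<|x|<T\}$, and put $I(r)=r^{-k}\int f(x/r)\,d|V|$. Testing stationarity with $f(x/r)x$ gives
\[rI'(r)=-r^{-k-1}\int\nabla f(x/r)\cdot x^\perp\,dV.\]
By the Cauchy--Schwarz inequality and the bound $|V|(B(0,Tr))\le Cr^k$,
\[|rI'(r)|^2\le C\int_{r/T<|x|<Tr}\frac{|x^\perp|^2}{|x|^{k+2}}\,dV.\]
Hence (\ref{mono}) gives $\int_0^R|rI'(r)|^2\,dr/r\le C|\log R|^{-a}$ for small $R$. By the Cauchy--Schwarz inequality again, the variation of $I$ on $\{2^j\le\log(1/r)\le2^{j+1}\}$ is at most $C2^{j(1-a)/2}$ for large $j$. This is summable, so $I(r)$ converges as $r\to0$.

Tangents give no mass to $\{0\}$, so all $W\in\VT(V,0)$ have the same measure $|W|$. They are rectifiable by Allard's compactness theorem (\cite{Sim83} 42.7), and so they coincide.
\end{proof}

\end{document}
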